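# De Giorgi type regularity for sub-Riemannian perimeter minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sets that minimize the perimeter associated with a system of Hörmander vector fields. In the Heisenberg group $\mathbb H^n$, $n\ge2$, we prove that the reduced boundary of a perimeter minimizer, or of an isoperimetric set, is a $C^\infty$ hypersurface, and that the rest of the boundary has Hausdorff dimension less than $2n+1$. No a priori regularity is assumed. This follows from an $\varepsilon$-regularity theorem on equiregular sub-Riemannian manifolds of any step, under a bracket condition on the tangent hyperplane. In Carnot groups this condition is also necessary. The main step is an intrinsic Taylor formula of arbitrary order for flat minimizing boundaries.

## 1. Introduction

Let $X_1,\dots,X_m$, $m\ge2$, be smooth and pointwise independent vector fields on an open set $\Omega\subset\mathbb R^N$. We declare them orthonormal, call their combinations *horizontal*, and write $\nabla u=\sum_i(X_iu)X_i$. The perimeter of a measurable set $E$ in an open set $U$ is

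$$P(E;U):=\sup\Big\{\int_E\operatorname{div}V:\ V\in C^1_c(U)\text{ horizontal},\ |V|\le1\Big\}.\tag{1.1}$$

If it is locally finite, $\mu_E$ denotes the perimeter measure and $\nu_E$ the outer horizontal unit normal. The model case is $\mathbb H^n=\mathbb R^{2n+1}$, with the fields $\partial_{x_i}-\frac12y_i\partial_t$ and $\partial_{y_i}+\frac12x_i\partial_t$.

Let $\mathcal D^j_z$ be the span at $z$ of the brackets of length at most $j$. We make two assumptions throughout.

**[H.1]** The dimension of each $\mathcal D^j_z$ is independent of $z$, and $\mathcal D_z^\kappa=\mathbb R^N$ for some $\kappa$.

**[H.2]** The set $E$ has locally finite perimeter, and there are $h\in C^\infty(\Omega)$ and $\Lambda\ge0$ such that

$$P(E;U)\le P(F;U)+\int(\chi_E-\chi_F)\,h+\Lambda|E\triangle F|^2\qquad\text{whenever }E\triangle F\Subset U\Subset\Omega.\tag{1.2}$$

Perimeter minimizers correspond to $h=0$ and $\Lambda=0$. The last term lets us include isoperimetric sets. Every smooth volume is the Lebesgue measure in suitable local coordinates, so the setting covers all equiregular sub-Riemannian manifolds.

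Inclusions involving $E$ are understood up to null sets. The boundary $\partial E$ consists of the points whose neighbourhoods all meet both $E$ and its complement in positive measure.

**Definition 1.1.** A point of $\partial E$ is *regular* if near it $E=\{\Phi<0\}$, with $\Phi\in C^\infty$ and $\nabla\Phi\ne0$. The other points form the relatively closed *singular set* $\Sigma$.

Locally, complete $X_1,\dots,X_m$ to a frame $X_1,\dots,X_N$, where $X_i$ is a bracket of length $w_i$ and the fields with $w_i\le j$ span $\mathcal D^j$. Put $Q:=\sum w_i$ and

$$\delta_r\xi:=(r^{w_i}\xi_i)_i,\qquad\|\xi\|:=\max_i|\xi_i|^{1/w_i},\qquad\mathcal Q_r:=\{\|\xi\|<r\}.$$

The blow-up of $E$ at the point $z$ and scale $r$ is

$$E_{z,r}:=\Theta_{z,r}^{-1}(E),\qquad\Theta_{z,r}(\xi):=\exp\Big(\sum_ir^{w_i}\xi_iX_i\Big)(z).$$

In a Carnot group, $\Theta_{z,r}(\xi)=z\cdot\delta_r\xi$. For a unit vector $\nu\in\mathbb R^m$ let $\ell_\nu(\xi):=\sum_{i\le m}\nu_i\xi_i$. The set $\{\ell_\nu<0\}$ is a *vertical half-space*. We call a set $F$ *$(\Phi,\varepsilon)$-flat in $U$* if

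$$U\cap\{\Phi<-\varepsilon\}\subset F\cap U\subset\{\Phi\le\varepsilon\}.$$

**Definition 1.2.** The direction $\nu$ is *plentiful at $z$* if the vectors $[\sum a_iX_i,\sum b_iX_i](z)$, with $a,b\in\nu^\perp\subset\mathbb R^m$, span $\mathcal D^2_z$ modulo $\mathcal D_z^1$.

The name comes from [23], where it denotes step two groups in which every direction has this property. The condition is open in $(z,\nu)$. It holds for every direction in $\mathbb H^n$, $n\ge2$, and on every contact manifold of dimension at least five, because a 2-form that vanishes on a hyperplane has rank at most two. For the same reason it holds in the complexification of any Carnot group, so there are examples of every step.

Our first result is a Taylor formula for $\partial E$. Polynomials are graded by $\deg\xi_i=w_i$, and $|\Phi|$ is the sum of the absolute values of the coefficients of the polynomial $\Phi$. Constants may depend on the vector fields, on $h,\Lambda$ and on the fixed data $z_0,\nu,k,\alpha$. They do not depend on $E$, $z$ or $r$.

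**Theorem 1.3.** *Let $\nu$ be plentiful at $z_0$, let $k\ge1$ be an integer and let $0<\alpha<1$. There is $C$ such that the following holds for every sufficiently small $\varepsilon>0$. Suppose that $z\in\partial E$, that $|z-z_0|+r\le\varepsilon^2$, and that $E_{z,r}$ is $(\ell_\nu,\varepsilon/2)$-flat in $\mathcal Q_1$. Then there is a polynomial $\Phi$ of degree at most $k$, with $\Phi(0)=0$ and $|\Phi-\ell_\nu|\le C\varepsilon$, such that*

$$E_{z,r}\ \text{is }(\Phi,\,C\varepsilon\lambda^{k+\alpha})\text{-flat in }\mathcal Q_\lambda\qquad\text{for every }0<\lambda\le1.$$

From it we derive the main result.

**Theorem 1.4.** *Let $\nu$ be plentiful at $z_0$. There is $\varepsilon_0>0$ such that, if $z\in\partial E$, $|z-z_0|+r\le\varepsilon_0$ and*

$$\big|(E_{z,r}\triangle\{\ell_\nu<0\})\cap\mathcal Q_1\big|\le\varepsilon_0,\tag{1.3}$$

*then every point of $\partial E\cap\Theta_{z,r}(\mathcal Q_{\varepsilon_0})$ is regular.*

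In a Carnot group, Theorem 1.4 fails for every direction that is not plentiful. To see this we lift an example in $\mathbb H^1$ due to Monti, Serra Cassano and Vittone [19].

**Proposition 1.5.** *Suppose that $\nu$ is not plentiful in a Carnot group. Then there are entire perimeter minimizers $E_a$, $a>0$, which are singular at the origin and converge to $\{\ell_\nu<0\}$ in $L^1_{\rm loc}$ as $a\to0$.*

*Proof.* Some nonzero linear form $\varphi$ on the second layer annihilates $[\nu^\perp,\nu^\perp]$. After rotating the frame and normalizing $\varphi$, we have $\ell_\nu=\xi_1$ and $\varphi([\cdot,\cdot])=d\xi_1\wedge d\xi_2$ on the first layer. The function $t:=\varphi(\xi)+\xi_1\xi_2/2$ then satisfies $\nabla t=\xi_1X_2$. Let

$$E_a:=\{\xi_1|\xi_1|/2+at<0\}.$$

Its boundary is $C^1$, but it is not $C^2$ at the origin. The fields

$$V_\sigma:=\frac{X_1+a\tanh(\xi_1/\sigma)X_2}{\sqrt{1+a^2}}$$

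are divergence free, have length at most one, and tend to $\nu_{E_a}$ at $\mu_{E_a}$-almost every point as $\sigma\to0$. If $E_a\triangle F\Subset U$, with $U$ bounded, then

$$P(F;U)\ge\int_U\langle V_\sigma,\nu_F\rangle\,d\mu_F=\int_U\langle V_\sigma,\nu_{E_a}\rangle\,d\mu_{E_a}\longrightarrow P(E_a;U).\qquad\square$$

We next bound the singular set. Dimensions refer to the Carnot–Carathéodory distance, for which a nonempty $\partial E$ has dimension $Q-1$.

**Theorem 1.6.** *Suppose that every direction is plentiful at every point. Then the regular points are dense in $\partial E$ and $\mu_E(\Sigma)=0$. Moreover, for every compact $K\subset\Omega$ there is $\vartheta>0$ such that $\Sigma\cap K$ has upper Minkowski dimension at most $Q-1-\vartheta$.*

**Corollary 1.7.** *Let $n\ge2$, and let $E$ be a perimeter minimizer in an open subset of $\mathbb H^n$, or an isoperimetric set of $\mathbb H^n$. Then the reduced boundary $\partial^*E$ is relatively open in $\partial E$ and is a non-characteristic $C^\infty$ hypersurface. The set $\partial E\setminus\partial^*E$ has Hausdorff dimension less than $2n+1$.*

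The singular set can be nonempty, since it contains the characteristic points of a smooth boundary. We do not determine the optimal $\vartheta$.

We now relate these results to earlier work. In Euclidean space, the smoothness of the reduced boundary is De Giorgi's theorem [9]. Its analogue in $\mathbb H^n$ has been a basic open question since the structure theorem of Franchi, Serapioni and Serra Cassano [12]. Leonardi and Rigot [15] proved that isoperimetric sets in Carnot groups have Ahlfors regular boundary.

Several parts of De Giorgi's programme have been carried out in $\mathbb H^n$. These include the Lipschitz approximation of Monti [17] and of Monti and Stefani [20], the height estimate of Monti and Vittone [21], and Monti's study of harmonic limits [18]. Pinamonti, Stefani and Verzellesi [23] extended the Lipschitz approximation to plentiful groups of step two. These works do not obtain the decay of the excess.

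The available smoothness theorems assume some regularity at the outset. Capogna, Citti and Manfredini [5] treat Euclidean Lipschitz intrinsic graphs in $\mathbb H^n$, $n\ge2$, that are limits of Riemannian minimal graphs with uniform Lipschitz bounds. Cheng, Hwang and Yang [6] treat $C^1$ surfaces in $\mathbb H^1$. To our knowledge, it was not known that the boundary of a general minimizer in $\mathbb H^n$ has any regular point.

Our scheme resembles the one that Polidoro, Rebucci and Stroffolini [24], following Wang [26], use for Kolmogorov equations. On a geometric sequence of intrinsic boxes, one compares the unknown with solutions of a model equation, using the comparison principle and interior estimates. One then sums the increments and identifies the limit with an intrinsic Taylor polynomial. Here the unknown is a set, and the model operator is the sub-Laplacian of the tangent hyperplane, which is hypoelliptic when $\nu$ is plentiful.

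We carry out the comparison by compactness, as in Caffarelli [3], Savin [25] and De Silva [10]. The compactness comes from De Giorgi's iteration [8], applied directly to $E$. As in [21], we use isoperimetric inequalities on slices parallel to the hyperplane. The Caccioppoli inequality is obtained by cutting $E$ with level sets of a test function. This avoids deforming $E$ by diffeomorphisms, which in general destroy the finiteness of (1.1).

Section 2 recalls the facts we need about tangent groups and perimeter. Section 3 proves that flat minimizers are uniformly close to harmonic graphs. Theorem 1.3 is proved in Section 4 and Theorem 1.4 in Section 5. Section 6 treats the singular set.

## 2. Tangent groups and perimeter

A *structure* is an orthonormal horizontal frame together with a smooth positive density $\omega$. Volumes, integrals, divergences and perimeters refer to the structure in use. They are invariant under changes of coordinates and orthogonal changes of frame. For compactly supported Lipschitz horizontal fields $V$,

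$$\int_E\operatorname{div}V=\int\langle V,\nu_E\rangle\,d\mu_E.\tag{2.1}$$

We use the coarea formula [13]: the horizontal variation of a function $u$ in $U$ equals $\int P(\{u>t\};U)\,dt$. Where $\nabla\Phi\neq0$, the mean curvature of the level sets of $\Phi$ is

$$H[\Phi]:=\operatorname{div}\big(\nabla\Phi/|\nabla\Phi|\big).$$

Define the rescaled structure by

$$X_i^{z,r}:=r^{w_i}\Theta_{z,r}^*X_i,\qquad\omega_{z,r}:=\frac{\det D\Theta_{z,r}}{\det D\Theta_{z,r}(0)},$$

and let $H_{z,r}$ be its mean curvature operator. In this structure, $E_{z,r}$ satisfies (1.2) with

$$h_{z,r}:=r\,h\circ\Theta_{z,r},\qquad\Lambda_{z,r}\le Cr^{Q+1}.$$

By Métivier's approximation theorem [16], $X_i^{z,r}$ and $\omega_{z,r}$ extend smoothly in $(z,r,\xi)$ to $r=0$. We have $\omega_{z,0}=1$, and the $X_i^{z,0}$ are the left-invariant fields of a Carnot group $\mathbb G_z$ in exponential coordinates. Its Lie algebra has layers $\mathfrak g_j=\mathcal D_z^j/\mathcal D_z^{j-1}$. If $z'=\Theta_{z,r}(\xi')$, then

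$$\Theta_{z,r}^{-1}\circ\Theta_{z',r}(\xi)=\exp\Big(\sum_i\xi_iX_i^{z,r}\Big)(\xi').\tag{2.2}$$

The right-hand side is smooth in all variables. It equals $\xi$ when $\xi'=0$, and it equals $\xi'\cdot\xi$ when $r=0$.

The Carnot–Carathéodory balls satisfy $B(z,cr)\subset\Theta_{z,r}(\mathcal Q_1)\subset B(z,Cr)$, locally uniformly [22]. For $z\in\partial E$ in a compact set and small $r$, we have the density estimates

$$\min\{|E\cap B(z,r)|,\,|B(z,r)\setminus E|\}\ge cr^Q,\qquad cr^{Q-1}\le\mu_E(B(z,r))\le Cr^{Q-1}.\tag{2.3}$$

These are standard. The last two terms of (1.2) are locally bounded by $C|E\triangle F|$, and one compares $E$ with $E\setminus B(z,r)$ and $E\cup B(z,r)$, using the isoperimetric inequalities of [13]. See [14] for the argument in metric spaces.

From now on $\nu$ is plentiful at $z_0$, and

$$\mathbb G:=\mathbb G_{z_0},\qquad\ell:=\ell_\nu,\qquad\mathbb W:=\{\ell=0\}.$$

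The hyperplane $\mathbb W$ is a subgroup of $\mathbb G$, invariant under dilations. Let $T_1^0,\dots,T^0_{m-1}$ be the left-invariant fields given by an orthonormal basis of $\nu^\perp$, and put $\Delta_\nu:=\sum_i(T_i^0)^2$. These fields are tangent to $\mathbb W$.

**Lemma 2.1.** *The fields $T_i^0$ satisfy Hörmander's condition on $\mathbb W$.*

*Proof.* Let $\mathfrak w$ be the Lie algebra they generate. By assumption, $[\nu,\nu^\perp]\subset\mathfrak g_2\subset\mathfrak w$. Since $\operatorname{ad}\nu$ is a derivation, $[\nu,\mathfrak w]\subset\mathfrak w$. Thus $\mathbb R\nu+\mathfrak w$ is a subalgebra containing $\mathfrak g_1$, so it is the whole algebra. Since $\mathfrak w\subset\ker\ell$, we get $\mathfrak w=\ker\ell$. $\square$

**Lemma 2.2.** *Given $\varepsilon>0$, the following holds for all sufficiently small $\varepsilon_0$. If $|z-z_0|+r\le\varepsilon_0$ and (1.3) holds, then $E_{z',r/4}$ is $(\ell,\varepsilon/2)$-flat in $\mathcal Q_1$ for every $z'\in\Theta_{z,r}(\mathcal Q_{\varepsilon_0})$.*

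*Proof.* Let $\sigma>0$ be small. By (2.3), a point of $\partial E_{z,r}\cap\mathcal Q_{1/2}$ with $|\ell|>\sigma$ contributes at least $c\sigma^Q$ to the left-hand side of (1.3). For small $\varepsilon_0$ there is no such point. Hence $\chi_{E_{z,r}}$ is constant on each of the convex sets $\mathcal Q_{1/2}\cap\{\pm\ell>\sigma\}$, and (1.3) determines the two constants. So $E_{z,r}$ is $(\ell,\sigma)$-flat in $\mathcal Q_{1/2}$. The map (2.2) is within $C\varepsilon_0$ of the identity, so $E_{z',r/4}$ is $(\ell,4\sigma+C\varepsilon_0)$-flat in $\mathcal Q_1$. $\square$

## 3. Preliminary results

In this section we consider sets that satisfy, in an open set $D$,

$$P(E;U)\le P(F;U)+\int(\chi_E-\chi_F)H_0+\beta|E\triangle F|\qquad\text{whenever }E\triangle F\Subset U\Subset D.\tag{3.1}$$

Here $H_0$ is a smooth function and $\beta\ge0$. We begin with the Caccioppoli inequality.

**Lemma 3.1.** *Assume (3.1). Let $\eta\ge0$ be Lipschitz, with $\operatorname{supp}\eta\cap\operatorname{supp}\chi_E$ compact in $D$. Then*

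$$\int\eta\,d\mu_E\le\int_E\big(|\nabla\eta|+(H_0+\beta)\eta\big).\tag{3.2}$$

*Moreover, for every smooth horizontal unit field $V$,*

$$\int\eta\,\big(1-\langle V,\nu_E\rangle\big)\,d\mu_E\le\int_E\big(|\nabla\eta|-V\eta+(H_0+\beta-\operatorname{div}V)\eta\big).\tag{3.3}$$

*Proof.* After multiplying by a cut-off function and a constant, we may assume that $\eta\le1$ and $\operatorname{supp}\eta\Subset U\Subset D$. Put $u:=(1-\eta)\chi_E$. For $0<t<1$, the sets $F_t:=\{u>t\}\subset E$ are competitors in (3.1), and

$$\int_0^1(\chi_E-\chi_{F_t})\,dt=\eta\chi_E.$$

By the coarea formula and the product rule,

$$\int_0^1P(F_t;U)\,dt\le\int_U(1-\eta)\,d\mu_E+\int_E|\nabla\eta|.$$

Integrating (3.1) in $t$ gives (3.2). Subtracting (2.1) for the field $\eta V$ gives (3.3). $\square$

We identify $\mathbb W$ with $\mathbb R^d$, $d=N-1$, and write $B_r$ for its Euclidean balls centred at $0$. The next lemma gives a Poincaré inequality and an isoperimetric inequality that are stable under perturbation of the fields. Its proof uses approximate exponentials, as in [22], and the averaging argument of [7].

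**Lemma 3.2.** *There are $\rho\in(0,\frac14)$, $\gamma\in(0,1]$, $C>0$ and a neighbourhood $\mathcal U$ of $(T_i^0)$ in $C^\infty(\overline B_1)$ with the following property. Let $I$ be a bounded open interval. Let $T_i$ be smooth fields on $I\times B_1$, in the variables $(s,y)$, with $T_is=0$ and $(T_i(s,\cdot))\in\mathcal U$ for all $s$. Let $g:I\times B_1\to[0,1]$ be such that the $T_ig$ are measures, and put $\|Tg\|:=\sum_i|T_ig|(I\times B_{1/2})$. Then:*

*(i)* $\displaystyle\int_I\int_{B_\rho}\int_{B_\rho}|g(s,y)-g(s,y')|\,dy\,dy'\,ds\le C\|Tg\|$.

*(ii) If $g=0$ outside $I\times B_\rho$ and $\int g(s,y)\,dy\le M$ for almost every $s$, then $|\{g=1\}|\le CM^\gamma\|Tg\|$.*

*Proof.* Choose brackets $S_1,\dots,S_d$, of lengths $l_1,\dots,l_d\le\kappa$, which for the system $(T_i^0)$ form a basis at $0$. For each $a$, a suitable commutator $G_a(t)$ of the flows $e^{\pm tT_i}$ satisfies

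$$G_a(t)y=y+t^{l_a}S_a(y)+t^{l_a+1}R_a(t,y),$$

where $R_a$ is bounded in $C^1$, uniformly in $\mathcal U$. The variable $s$ is a parameter. For $\tau\in(0,\sigma_0)^d$ put

$$F_\tau:=G_1(\tau_1^{1/l_1})\circ\dots\circ G_d(\tau_d^{1/l_d}).$$

Then $\partial_{\tau_a}F_\tau(y)=S_a(y)+O(|\tau|^{1/\kappa})$.

Choose $\sigma_0$ small, and then $\rho$ and $\mathcal U$ small. For $y\in B_\rho$, the differential of $\tau\mapsto F_\tau(y)$ is then close to a fixed invertible matrix. So this map is injective, its Jacobian lies between two positive constants, and its image contains a ball $B'$ independent of $s$ and $y$. All the trajectories involved stay in $B_{1/4}$.

For a single flow and small $t$,

$$\int_{I\times B_{1/4}}|g\circ e^{tT_i}-g|\le C|t|\,\|Tg\|,$$

as one sees by differentiating $\int(g\circ e^{tT_i})\varphi$ in $t$, for a test function $\varphi$. Summing over the flows in $F_\tau$ gives

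$$\int_{I\times B_\rho}|g(s,F_\tau y)-g(s,y)|\,ds\,dy\le C|\tau|^{1/\kappa}\|Tg\|.\tag{3.4}$$

Integration in $\tau$ gives (i) with $y'$ ranging over $B'$. The triangle inequality then gives (i).

In (ii) we may assume $0<M\le|B_\rho|$. The mean of $g(s,F_\tau y)$ over $\tau\in(0,\sigma)^d$ is at most $C_1M\sigma^{-d}$. Take $\sigma:=(2C_1M)^{1/d}$, which is less than $\sigma_0$ if $\rho$ is small. Where $g(s,y)=1$, the integrand in (3.4) then has mean at least $1/2$. This proves (ii) with $\gamma=1/(d\kappa)$. $\square$

We say that a structure is in *normal form* if it has an orthonormal frame $Z,T_1,\dots,T_{m-1}$ with

$$Z=b\,\partial_s,\qquad T_is=0,\qquad\tfrac12\le b,\omega\le2.$$

Note that $\operatorname{div}Z=H[s]$.

**Proposition 3.3.** *There is $\theta\in(0,\frac12)$ with the following property. Let $0<\varepsilon\le\theta$ and $D_r:=(-2\varepsilon,2\varepsilon)\times B_r$. Consider a structure in normal form on $D_1$, with $(T_i(s,\cdot))\in\mathcal U$ and $|\operatorname{div}Z|\le1$. Suppose that $E$ is $(s,\varepsilon)$-flat in $D_1$ and satisfies (3.1) there, with $H_0=\operatorname{div}Z$ and $\beta=\theta\varepsilon$. Then, in $D_{\rho/4}$,*

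$$E\subset\{s<(1-\theta)\varepsilon\}\qquad\text{or}\qquad E\supset\{s<-(1-\theta)\varepsilon\}.$$

*Proof.* The constants $C$ below do not depend on $\theta$. Let $\nu'$ be the component of $\nu_E$ orthogonal to $Z$. Then

$$|\partial_s\chi_E|\le C\mu_E,\qquad|T_i\chi_E|\le C|\nu'|\mu_E,\qquad|\nu'|^2\le2\big(1-\langle Z,\nu_E\rangle\big).$$

Put $A(t,r):=|E\cap D_r\cap\{s>t\}|$ and $E_s:=\{y:(s,y)\in E\}$.

*Step 1: three estimates.* Let $-\varepsilon\le t<t'<\varepsilon$ and $0<r<R\le\frac34$. Let $\zeta(y)$ be a cut-off function between $B_r$ and $B_R$. Inequality (3.2) with $\eta=\zeta\min\{(s-t)_+/(t'-t),1\}$ gives

$$\mu_E(D_r\cap\{s>t'\})\le C\,\frac{A(t,R)-A(t',R)}{t'-t}+C\,\frac{A(t,R)}{R-r}.\tag{3.5}$$

Since $\chi_E=0$ for $s>\varepsilon$, integrating $\partial_s\chi_E$ gives

$$|E_s\cap B_r|\le C\mu_E(D_r\cap\{s>t'\})\qquad\text{for almost every }s>t'.\tag{3.6}$$

Now take $\eta=(s-t)_+\zeta^2$. Where $\eta>0$ we have $Z\eta=b\zeta^2$, and therefore

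$$|\nabla\eta|-Z\eta\le\frac{\sum_i(T_i\eta)^2}{2Z\eta}\le4(s-t)^2\sum_i(T_i\zeta)^2.$$

If $\lambda\ge\max\{\varepsilon-t,\beta\}$, inequality (3.3) with $V=Z$ yields

$$\int_{D_r\cap\{s>t'\}}|\nu'|^2\,d\mu_E\le\frac{C\lambda^2}{(t'-t)(R-r)^2}\,A(t,R).\tag{3.7}$$

*Step 2: a nearly empty band lowers the height.* We claim that there is $\theta_1>0$, independent of $\theta$, with the following property. Let $-\varepsilon\le t<t'<\varepsilon$, and suppose that $\lambda:=\varepsilon-t'\ge\beta$, that $\varepsilon\le\theta_1$, and that

$$|E\cap((t,t')\times B_\rho)|\le\theta_1(t'-t).\tag{3.8}$$

Then $E\cap D_{\rho/4}\subset\{s<\varepsilon-\lambda/2\}$.

To prove this, set

$$t_i:=\varepsilon-\tfrac\lambda2(1+2^{-i}),\qquad r_i:=\tfrac\rho4(1+2^{-i}),\qquad a_i:=A(t_i,r_i)/\lambda.$$

By (3.5), (3.6) and (3.8), $a_0\le C\theta_1$. Let $r_i':=(r_i+r_{i+1})/2$ and $U_i:=D_{r_i'}\cap\{s>t_{i+1}\}$. By (3.5) and (3.7),

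$$\mu_E(U_i)\le C4^ia_i,\qquad\int_{U_i}|\nu'|^2\,d\mu_E\le C8^i\lambda^2a_i.$$

Apply Lemma 3.2(ii) on $I=(t_{i+1},2\varepsilon)$ to $g=\zeta\chi_E$, where $\zeta$ is a cut-off function between $B_{r_{i+1}}$ and $B_{r_i'}$. The product rule and the Cauchy–Schwarz inequality give $\|Tg\|\le C8^i\lambda a_i$. By (3.6) we may take $M=C4^ia_i$. Hence

$$a_{i+1}\le C\,32^i\,a_i^{1+\gamma}.$$

If $\theta_1$ is small, then $a_i\to0$, which proves the claim.

*Step 3: some band is nearly empty or nearly full.* Let $J$ be a large integer, and set $\theta:=\min\{\theta_1,2^{-J-2}\}$. Consider the disjoint intervals

$$I_i:=(\varepsilon-\lambda_i,\ \varepsilon-\lambda_i/2),\qquad\lambda_i:=2^{-i}\varepsilon,\qquad i=1,\dots,J.$$

By (3.5), $\mu_E(D_{1/2}\cap\{s>0\})\le C$. So one of them, $I=I_i$, satisfies $\mu_E(I\times B_{1/2})\le C/J$. Inequality (3.7), with $t=\varepsilon-2\lambda_i$, $t'=\varepsilon-\lambda_i$ and $\lambda=2\lambda_i$, gives

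$$\int_{I\times B_{1/2}}|\nu'|^2\,d\mu_E\le C|I|^2.$$

Consequently, on this band,

$$\|T\chi_E\|\le C|I|J^{-1/2},\qquad|\partial_s\chi_E|(I\times B_{1/2})\le C/J.$$

Put $U:=I\times B_\rho$. We estimate $\iint_{U\times U}|\chi_E(p)-\chi_E(p')|$ by changing first $y$, using Lemma 3.2(i), and then $s$. The result is

$$|U\cap E|\,|U\setminus E|\le C|I|^2J^{-1/2}.$$

Fix $J$ so large that one of the two factors must be at most $\theta_1|I|$.

If $|U\cap E|\le\theta_1|I|$, Step 2 with $\lambda=\lambda_i/2$ gives the first alternative, because $\lambda_i/4\ge\theta\varepsilon$. Otherwise, replace $E$ by its complement and $s$ by $-s$. This preserves all the hypotheses, since $H_0$ and $Z$ both change sign. Step 2 applies to the band $-I$, with $\lambda\ge\varepsilon$, and gives the second alternative. $\square$

We can now compare flat minimizers with solutions of the model equation.

**Proposition 3.4.** *Consider structures converging to that of $\mathbb G$, and functions $\Phi_j\to\ell$, both in $C^\infty(\overline{\mathcal Q}_1)$. Let $\varepsilon_j\to0$. Suppose that $E_j$ is $(\Phi_j,\varepsilon_j)$-flat in $\mathcal Q_1$. Suppose also that, for the $j$-th structure, $E_j$ satisfies (3.1) in $\mathcal Q_1\cap\{|\Phi_j|<5\varepsilon_j\}$ with $H_0=H[\Phi_j]$ and $\beta=\beta_j=o(\varepsilon_j)$.*

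*Then there is a smooth function $\phi$ on $\mathbb W\cap\mathcal Q_{1/2}$, with $|\phi|\le1$ and $\Delta_\nu\phi=0$, such that along a subsequence*

$$\Phi_j(\xi_j)/\varepsilon_j\to\phi(y)\qquad\text{whenever }\xi_j\in\partial E_j,\quad\xi_j\to y\in\mathbb W\cap\mathcal Q_{1/2}.$$

*Proof.* *Step 1: coordinates.* Let $V_j:=\nabla\Phi_j/|\nabla\Phi_j|^2$. For $y\in\mathbb W\cap\mathcal Q_{3/4}$ and $s$ in a small fixed interval, put

$$\Xi_j(s,y):=\exp\big((s-\Phi_j(y))V_j\big)(y).$$

These maps converge smoothly to the volume preserving diffeomorphism $(s,y)\mapsto y\cdot\exp(s\nu)$. So they are coordinates for large $j$, and in them $\Phi_j=s$ and $V_j=\partial_s$.

Complete $Z=\nabla\Phi_j/|\nabla\Phi_j|$ to an orthonormal frame by applying the Gram–Schmidt process to the chosen basis of $\nu^\perp$. The structure is then in normal form. Moreover $b,\omega\to1$, $\operatorname{div}Z\to0$, and $T_i(s,\cdot)\to T_i^0$ smoothly as $j\to\infty$ and $s\to0$.

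Along a subsequence, the sets $\{(s/\varepsilon_j,y):(s,y)\in\partial E_j\}$ converge in the Kuratowski sense to a relatively closed set $\Gamma\subset[-1,1]\times(\mathbb W\cap\mathcal Q_{3/4})$. By flatness, every line $y=\text{const}$ meets $\partial E_j$. Hence every fibre of $\Gamma$ is nonempty.

*Step 2: $\Gamma$ is a graph.* Suppose that the fibre over $y_0$ has maximum $c+e$ and minimum $c-e$, with $e>0$. Choose $e'\in(e,2e)$ with $(1-\theta)e'<e$. Since $\Gamma$ is closed, there is $\lambda>0$ such that, for large $j$, the part of $\partial E_j$ over $y_0\cdot\delta_\lambda\overline B_1$ lies in $\{|s-c\varepsilon_j|<e'\varepsilon_j\}$. Change variables by

$$s=c\varepsilon_j+\lambda s',\qquad y=y_0\cdot\delta_\lambda y',$$

multiply the frame by $\lambda$, and divide the volume by $\lambda^Q$.

The new structure is in normal form, and the new set is $(s',\varepsilon_j')$-flat with $\varepsilon_j':=e'\varepsilon_j/\lambda$. The slab $|s'|<2\varepsilon_j'$ lies in $|s|<5\varepsilon_j$, so (3.1) holds there with $\beta=\lambda\beta_j=o(\varepsilon_j')$. In this slab the new tangential fields still converge to $T_i^0$, because $\lambda$ is fixed and the $T_i^0$ are left-invariant and homogeneous.

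Proposition 3.3 therefore applies for large $j$. It excludes one of the two points $(c\pm e,y_0)$ from $\Gamma$, a contradiction. So $\Gamma$ is the graph of a function $\phi$. This function is continuous, since it is bounded and its graph is closed.

*Step 3: the equation.* Suppose that $\phi-\psi$ has a local maximum at $y_0$, where $\psi$ is smooth and $\Delta_\nu\psi(y_0)<0$. After adding $|y-y_0|^4$ and a constant to $\psi$, we find a ball $B$ around $y_0$ such that

$$\Delta_\nu\psi\le-c<0\ \text{ and }\ |\psi|<2\ \text{ in }B,\qquad\phi<\psi\ \text{ on }\partial B,\qquad\phi(y_0)>\psi(y_0).$$

In $(-5\varepsilon_j,5\varepsilon_j)\times B$, let $\Psi:=s-\varepsilon_j\psi(y)$ and $V:=\nabla\Psi/|\nabla\Psi|$. Then

$$V=Z-\varepsilon_jb^{-1}\sum_i(T_i\psi)T_i+O(\varepsilon_j^2)\quad\text{in }C^1,$$

so that

$$\operatorname{div}V=H_0-\varepsilon_j\Delta_\nu\psi+o(\varepsilon_j).$$

For large $j$, the function $\eta=\Psi_+$ satisfies the support condition of Lemma 3.1. Indeed, near $\partial B$ the set $E_j$ lies below the graph $s=\varepsilon_j(\phi+o(1))$. Since $|\nabla\eta|=V\eta$, inequality (3.3) gives

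$$0\le\big(-c\varepsilon_j+o(\varepsilon_j)\big)\int_{E_j}\Psi_+.$$

Thus $E_j\subset\{\Psi\le0\}$ over $B$. This contradicts $\phi(y_0)>\psi(y_0)$.

The same argument applies to the complements, so $\phi$ is a viscosity solution of $\Delta_\nu\phi=0$. By Lemma 2.1 and Bony's theorem [2], $\mathbb W$ has a basis of open sets on which the Dirichlet problem for $\Delta_\nu$, with continuous data, has a solution that is smooth inside. Let $\phi'$ be such a solution with boundary values $\phi$. Let $x$ be the linear coordinate with $T_i^0x=\delta_{i1}$, so that $\Delta_\nu x^2=2$. Testing $\phi$ against $\phi'\pm\sigma x^2$ and letting $\sigma\to0$ shows that $\phi=\phi'$. $\square$

## 4. Taylor formula

In this section we prove Theorem 1.3. Let $\mathcal P$ be the space of polynomials of degree at most $k$ that vanish at $0$. Let $\Pi_jg$ be the intrinsic Taylor polynomial of $g$ at $0$, that is, the sum of the monomials of degree at most $j$ in its Taylor series. We set $\Pi_{-1}:=0$. The ordinary Taylor formula gives

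$$|g-\Pi_jg|(\xi)\le C\|g\|_{C^{j+1}}\|\xi\|^{j+1}\tag{4.1}$$

on any box $\mathcal Q_R$ with $R\le1$. The same holds for functions on $\mathbb W$.

For $\Phi\in\mathcal P$ close to $\ell$, put

$$R_{z,r}[\Phi]:=H_{z,r}[\Phi]-h_{z,r},\qquad\mathcal F_{z,r}(\Phi):=\Pi_{k-2}R_{z,r}[\Phi].$$

We call $\Phi$ *admissible for $(z,r)$* if $\mathcal F_{z,r}(\Phi)=0$. For $0<\lambda\le1$ let $\Phi^\lambda:=\lambda^{-1}\Phi\circ\delta_\lambda$. Then

$$R_{z,\lambda r}[\Phi^\lambda]=\lambda\,R_{z,r}[\Phi]\circ\delta_\lambda,\qquad|\Phi^\lambda-\ell|\le|\Phi-\ell|.\tag{4.2}$$

In particular, $\Phi$ is admissible for $(z,r)$ if and only if $\Phi^\lambda$ is admissible for $(z,\lambda r)$.

**Lemma 4.1.** *If $|z-z_0|+r$ and $|\Phi-\ell|$ are small enough, then:*

*(i) there is an admissible $\Phi'\in\mathcal P$ with $|\Phi'-\Phi|\le C|\mathcal F_{z,r}(\Phi)|$;*

*(ii) if $\Phi$ is admissible, then in $\mathcal Q_1$*

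$$|R_{z,r}[\Phi](\xi)|\le C\big(|z-z_0|+r+|\Phi-\ell|^2\big)\|\xi\|^{k-1}.$$

*Proof.* The function $R_{z,r}[\Phi]$ depends smoothly on $(z,r,\Phi)$ and vanishes at $(z_0,0,\ell)$. Its differential in $\Phi$ there is $q\mapsto\Delta_\nu q$.

We claim that $\Delta_\nu$ maps $\mathcal P$ onto the polynomials of degree at most $k-2$. Let $x$ be the linear coordinate with $T_i^0x=\delta_{i1}$. If $g$ is a homogeneous polynomial and $j\ge0$, then

$$\Delta_\nu(x^{j+2}g)=(j+2)(j+1)x^jg+x^{j+1}g',\qquad g':=2(j+2)T_1^0g+x\Delta_\nu g.$$

Here $g'$ is homogeneous of degree $\deg g-1$, and $g'=0$ if $g$ is constant. By induction on $\deg g$, every $x^jg$ of degree at most $k-2$ lies in the range. This proves the claim.

Let $L$ be a right inverse of $\Delta_\nu$. The map $p\mapsto p-\mathcal F_{z,r}(\Phi+Lp)$ is a $\frac12$-contraction of the ball $|p|\le2|\mathcal F_{z,r}(\Phi)|$ into itself. Its fixed point gives (i).

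For (ii), write $R_{z,r}[\Phi]=\Delta_\nu(\Phi-\ell)+g$, where

$$\|g\|_{C^{k-1}(\mathcal Q_1)}\le C\big(|z-z_0|+r+|\Phi-\ell|^2\big).$$

The term $\Delta_\nu(\Phi-\ell)$ is a polynomial of degree at most $k-2$. Admissibility therefore gives $R_{z,r}[\Phi]=g-\Pi_{k-2}g$, and (4.1) applies. $\square$

**Lemma 4.2.** *There are $\lambda_0,\sigma\in(0,1)$ and $C_0$ with the following property. Let $z\in\partial E$, and let $\Phi$ be admissible for $(z,r)$. Suppose that $E_{z,r}$ is $(\Phi,\varepsilon)$-flat in $\mathcal Q_1$, and that*

$$|z-z_0|+r+\varepsilon+|\Phi-\ell|\le\sigma,\qquad\sup_{\mathcal Q_1}|R_{z,r}[\Phi]|\le\sigma\varepsilon.$$

*Then there is an admissible $\Phi'$, with $|\Phi'-\Phi|\le C_0\varepsilon$, such that $E_{z,r}$ is $(\Phi',\varepsilon\lambda_0^{k+\alpha})$-flat in $\mathcal Q_{\lambda_0}$.*

*Proof.* We first fix $\lambda_0$ and $C_0$. Suppose that $\Delta_\nu\phi=0$ and $|\phi|\le1$ in $\mathbb W\cap\mathcal Q_{1/2}$, with $\phi(0)=0$. By hypoellipticity, $\phi$ is bounded in $C^{k+1}(\mathbb W\cap\mathcal Q_{1/4})$ by a fixed constant. Since $\Delta_\nu$ is homogeneous, $\Delta_\nu\Pi_k\phi=\Pi_{k-2}\Delta_\nu\phi=0$. Extend $\Pi_k\phi$ to $\mathbb G$ by

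$$q(\exp(s\nu)\cdot y):=\Pi_k\phi(y),\qquad y\in\mathbb W.$$

The map $\exp(s\nu)\cdot y\mapsto y$ is polynomial and commutes with dilations, so $q\in\mathcal P$. By left invariance, $\Delta_\nu q=0$ in $\mathbb G$. For a fixed constant $C_1$,

$$|q|\le C_1,\qquad|\phi(y)-q(y)|\le C_1\|y\|^{k+1}\quad\text{in }\mathbb W\cap\mathcal Q_{1/4}.$$

Choose $\lambda_0<\frac18$ with $C_1(2\lambda_0)^{k+1}\le\frac12\lambda_0^{k+\alpha}$, and put $C_0:=C_1+1$.

Suppose that the statement fails for a sequence $\sigma_j\to0$, with data $z_j,r_j,\varepsilon_j,\Phi_j$ and rescaled sets $E_j$. The slab $\mathcal Q_1\cap\{|\Phi_j|<5\varepsilon_j\}$ has volume at most $C\varepsilon_j$. In this slab, (1.2) therefore implies (3.1) with

$$H_0=H_{z_j,r_j}[\Phi_j],\qquad\beta_j=\sigma_j\varepsilon_j+Cr_j^{Q+1}\varepsilon_j=o(\varepsilon_j).$$

Let $\phi$ be given by Proposition 3.4. Since $0\in\partial E_j$ and $\Phi_j(0)=0$, we have $\phi(0)=0$. Let $q$ be the associated polynomial.

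Since $\Phi_j$ is admissible and $\Delta_\nu q=0$, we have $\mathcal F_{z_j,r_j}(\Phi_j-\varepsilon_jq)=o(\varepsilon_j)$. Lemma 4.1(i) gives admissible polynomials

$$\Phi_j'=\Phi_j-\varepsilon_jq+o(\varepsilon_j).$$

For large $j$ we have $|\Phi_j'-\Phi_j|\le C_0\varepsilon_j$. By Proposition 3.4,

$$\sup_{\partial E_j\cap\mathcal Q_{2\lambda_0}}|\Phi_j'|\le\varepsilon_j\big(C_1(2\lambda_0)^{k+1}+o(1)\big)<\varepsilon_j\lambda_0^{k+\alpha}.$$

Take a point of $\mathcal Q_{\lambda_0}$ where $\Phi_j'>\varepsilon_j\lambda_0^{k+\alpha}$, and move it a distance $C\varepsilon_j$ in the Euclidean direction $(\nu,0)$. Along this segment $\Phi_j'$ increases, so the segment misses $\partial E_j$. It ends in $\{\Phi_j>\varepsilon_j\}$. Hence the starting point is exterior to $E_j$. The other inclusion is proved in the same way. So $\Phi_j'$ satisfies the conclusion, a contradiction. $\square$

*Proof of Theorem 1.3.* Put $\lambda_j:=\lambda_0^j$ for $j\ge1$. We construct polynomials $\Phi_j$, $j\ge0$, admissible for $(z,r)$, such that

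$$E_{z,r}\text{ is }(\Phi_j,\varepsilon\lambda_0^{j(k+\alpha)})\text{-flat in }\mathcal Q_{\lambda_0^j},\qquad|\Phi_j-\ell|\le\varepsilon+C_0\varepsilon\sum_{i<j}\lambda_0^{i\alpha}.\tag{4.3}$$

Lemma 4.1(i) gives an admissible $\Phi_0$ with $|\Phi_0-\ell|\le C\varepsilon^2\le\varepsilon/2$. It satisfies (4.3).

Suppose that $\Phi_j$ has been constructed. Put $\lambda:=\lambda_0^j$ and $\varepsilon_j:=\varepsilon\lambda^{k-1+\alpha}$. Then $E_{z,\lambda r}$ is $(\Phi_j^\lambda,\varepsilon_j)$-flat in $\mathcal Q_1$. By (4.2) and Lemma 4.1(ii),

$$\sup_{\mathcal Q_1}|R_{z,\lambda r}[\Phi_j^\lambda]|\le C\varepsilon^2\lambda^k\le\sigma\varepsilon_j,$$

provided that $\varepsilon$ is small, independently of $j$. Lemma 4.2 applies at scale $\lambda r$. Writing the resulting polynomial as $\Phi_{j+1}^\lambda$, we have

$$|(\Phi_{j+1}-\Phi_j)^\lambda|\le C_0\varepsilon\lambda^{k-1+\alpha}.$$

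It follows that $|\Phi_{j+1}-\Phi_j|\le C_0\varepsilon\lambda^\alpha$, so (4.3) holds for $j+1$.

More precisely, the part of $\Phi_{j+1}-\Phi_j$ of degree $p$ has norm at most $C_0\varepsilon\lambda^{k+\alpha-p}$. Hence $\Phi_j$ converges to some $\Phi\in\mathcal P$ with $|\Phi-\ell|\le C\varepsilon$, and for $j\ge1$

$$\sup_{\mathcal Q_{\lambda_j}}|\Phi-\Phi_j|\le C_0\varepsilon\sum_{p=1}^k\lambda_j^{p}\sum_{i\ge j}\lambda_i^{k+\alpha-p}\le C\varepsilon\lambda_j^{k+\alpha}.$$

Together with (4.3), this proves the theorem at the radii $\lambda_0^j$, $j\ge0$. Enlarging $C$ gives it at all radii. $\square$

## 5. Proof of Theorem 1.4

Call $z\in\partial E$ a *flat point* if, along some sequence $r_j\to0$, the sets $E_{z,r_j}$ converge in $L^1_{\rm loc}$ to a vertical half-space whose normal is plentiful at $z$.

**Lemma 5.1.** *Let $z_0$ be a flat point and let $l\ge1$. Then, near $z_0$, the set $E$ is bounded by a non-characteristic hypersurface of class $C^l$ and lies on one side of it.*

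*Proof.* Let $\nu$ be the normal of the limit half-space. Take $k:=\kappa(l+1)$ and $\alpha:=\frac12$. By Lemma 2.2, there are a scale $r$ and a neighbourhood $U$ of $z_0$ such that Theorem 1.3 applies at $(z,r)$ for every $z\in\partial E\cap U$. It gives polynomials $\Phi_z$ with $|\Phi_z-\ell|\le\frac12$. In the rest of this proof, constants may depend on this fixed $r$.

Put $f_z:=\Phi_z\circ\Theta_{z,r}^{-1}$. Choose linear coordinates $(x',x_N)$ with $\partial_{x_N}=\sum\nu_iX_i(z_0)$. After shrinking $U$, the functions $f_z$ are uniformly bounded in $C^{l+1}(U)$, and

$$f_z(z)=0,\qquad\partial_{x_N}f_z\ge c>0\quad\text{in }U.$$

Since $\|\Theta_{z,r}^{-1}(\tilde z)\|\le C|z-\tilde z|^{1/\kappa}$, Theorem 1.3 gives

$$|f_z(\tilde z)|\le C|z-\tilde z|^{l+1}\qquad\text{for all }z,\tilde z\in\partial E\cap U.\tag{5.1}$$

For two boundary points $z=(x',x_N)$ and $\tilde z=(\tilde x',\tilde x_N)$, it follows that

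$$c|x_N-\tilde x_N|\le C|x'-\tilde x'|+C|z-\tilde z|^2.$$

So, in a smaller neighbourhood, $\partial E$ is contained in a Lipschitz graph.

By Theorem 1.3 at $z_0$, for small $t>0$ the point $z_0+te_N$ is exterior to $E$ and the point $z_0-te_N$ is interior. Hence every nearby segment parallel to the one joining them meets $\partial E$. Thus $\partial E$ is locally the whole graph of a Lipschitz function $g(x')$, and $E$ is its subgraph.

By the implicit function theorem, $\{f_z=0\}$ is the graph of a function $g_z$ with uniform $C^{l+1}$ bounds. By (5.1),

$$|g(\tilde x')-g_z(\tilde x')|\le C|x'-\tilde x'|^{l+1}.$$

So at every point $g$ is approximated to order $l+1$ by a polynomial of Euclidean degree $l$, with a uniform constant. By Campanato's characterization of Hölder spaces [4], $g\in C^l$. The horizontal vector $\partial_{x_N}$ is transversal to the graph at $z_0$, so the graph is non-characteristic near $z_0$. $\square$

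*Proof of Theorem 1.4.* Fix a small $\varepsilon$ for which Theorem 1.3 holds with $k=1$ and $\alpha=\frac12$. Choose $\varepsilon_0$ much smaller than $\varepsilon^2$, and as in Lemma 2.2. Then Theorem 1.3 applies at $(z',r/4)$ for every $z'\in\partial E\cap\Theta_{z,r}(\mathcal Q_{\varepsilon_0})$.

The resulting polynomial has degree one. It is therefore a positive multiple of some $\ell_{\nu'}$, with $|\nu'-\nu|\le C\varepsilon$. It follows that $E_{z',t}\to\{\ell_{\nu'}<0\}$ as $t\to0$. Plentifulness is an open condition, so $\nu'$ is plentiful at $z'$ if $\varepsilon$ is small.

Hence every point of the relatively open set $\partial E\cap\Theta_{z,r}(\mathcal Q_{\varepsilon_0})$ is flat. By Lemma 5.1, this set is a non-characteristic hypersurface of class $C^l$ for every $l$, with $E$ on one side of it. $\square$

## 6. The singular set

We use the following theorem of Ambrosio, Kleiner and Le Donne [1]. If $F$ has locally finite perimeter in a Carnot group, then for $\mu_F$-almost every $\xi$ there is a sequence $t_i\to0$ such that $\delta_{1/t_i}(\xi^{-1}\cdot F)$ converges in $L^1_{\rm loc}$ to a vertical half-space.

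*Proof of Theorem 1.6.* We first show that $\Sigma$ is porous in $\partial E$. That is, there are $c,r_0>0$ such that, for every $z\in\partial E\cap K$ and $r\le r_0$,

$$B(z',cr)\subset B(z,r)\setminus\Sigma\qquad\text{for some }z'\in\partial E.\tag{6.1}$$

Suppose not. Then there are sets $E^j$ satisfying [H.2], points $z_j\to z_0$ and radii $r_j\to0$ for which (6.1) fails with $c=1/j$. By (2.3), the sets $F_j:=E^j_{z_j,r_j}$ have locally bounded perimeter in their rescaled structures. By the compactness theorem for $BV$ functions along smoothly converging Hörmander systems [11], a subsequence converges in $L^1_{\rm loc}$ to a set $F$ of locally finite perimeter in $\mathbb G_{z_0}$.

The volume bounds in (2.3) pass to the limit. Hence $0\in\partial F$, and every neighbourhood of $0$ has positive $\mu_F$-measure. By [1], there is a point $\xi_0\in\partial F$, as close to $0$ as we wish, at which some half-space $\{\ell_\nu<0\}$ is a blow-up of $F$. Let $\varepsilon_0$ be the constant of Theorem 1.4 for $(z_0,\nu)$. Fix a small $t$ such that $\delta_{1/t}(\xi_0^{-1}\cdot F)$ is within $\varepsilon_0/2$ of this half-space in $L^1(\mathcal Q_1)$.

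Choose $\xi_j\in\partial F_j$ with $\xi_j\to\xi_0$, and put $z_j':=\Theta_{z_j,r_j}(\xi_j)$. By (2.2),

$$E^j_{z_j',tr_j}\to\delta_{1/t}(\xi_0^{-1}\cdot F)\qquad\text{in }L^1(\mathcal Q_1).$$

For large $j$, Theorem 1.4 shows that a ball $B(z_j',c'r_j)\subset B(z_j,r_j)$ contains no singular point, with $c'>0$ independent of $j$. This contradiction proves (6.1), and with it the density of the regular points.

Now let $S_t$ be the $t$-neighbourhood of $\Sigma\cap K$. Let $M(t)$ be the cardinality of a maximal $t$-separated subset of $\Sigma\cap K$. By (2.3), $\mu_E(S_t)$ is comparable to $M(t)\,t^{Q-1}$.

The balls of radius $t/2$ around these points are disjoint. By (6.1), each of them contains a ball of radius $ct/4$, centred on $\partial E$, that lies in $S_t\setminus S_{ct/4}$. Using (2.3) again, we find $c_1>0$ such that

$$\mu_E(S_{ct/4})\le(1-c_1)\,\mu_E(S_t).$$

Iteration gives $\mu_E(S_t)\le Ct^\vartheta$ for some $\vartheta>0$. Therefore $\mu_E(\Sigma\cap K)=0$ and $M(t)\le Ct^{-(Q-1-\vartheta)}$. $\square$

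*Proof of Corollary 1.7.* In $\mathbb H^n$, $n\ge2$, every direction is plentiful, and $Q=2n+2$. Perimeter minimizers satisfy [H.2] by definition.

Let $E$ be an isoperimetric set, and put $p:=(Q-1)/Q$. By dilation invariance, $P(F)\ge P(E)(|F|/|E|)^p$ for every $F$ of finite volume. Moreover,

$$t^p\ge1+p(t-1)-C(t-1)^2\qquad\text{for all }t\ge0.$$

Hence $E$ satisfies (1.2), with the constant function $h=pP(E)/|E|$ and with $\Lambda=CP(E)/|E|^2$.

By the blow-up theorem of [12], at every $z\in\partial^*E$ the sets $E_{z,r}$ converge in $L^1_{\rm loc}$ to a vertical half-space. So $z$ is regular by Theorem 1.4. Conversely, every regular point belongs to $\partial^*E$. Thus $\partial E\setminus\partial^*E=\Sigma$, and Theorem 1.6 applies.

Finally, a single $\vartheta$ works for the whole of $\Sigma$. For perimeter minimizers this follows from invariance under translations and dilations. For isoperimetric sets it follows from their boundedness [15]. $\square$
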